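\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]

\title[Entire positive solutions of the Choquard equations]
{Symmetry and uniqueness of entire positive solutions\\ to the nonlinear Choquard equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study positive solutions of
\[
-\Delta u+u=(I_\alpha*u^p)u^{p-1}\quad\text{in }\R^N
\]
with subcritical $p$, assuming nothing about their energy, size or decay.
We prove that a solution is radially symmetric as soon as
$\liminf_{R\to\infty}R^{-1}\int_{B_R}u^p=0$. For $\alpha\ge N-1$ this covers every positive solution.
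In the range where ground states exist, we deduce that the equation has exactly one positive solution
up to translation if and only if $p\ge2$ and $\alpha\ge N-1$.
The Choquard--Pekar equation lies at the corner of this region.
The same method shows that every positive solution of the supercritical Lane--Emden equation in $\R^3$
is radially symmetric.
\end{abstract}

\maketitle

\section{Introduction}
Fix $N\ge1$, $\alpha\in(0,N)$ and an exponent $p$ with
\begin{equation}\label{sub}
p>1,\qquad (N-2)p<N+\alpha .
\end{equation}
The subject of this paper is the Choquard equation
\begin{equation}\label{main}
-\Delta u+u=(I_\alpha*u^p)u^{p-1}\quad\text{in }\R^N,
\end{equation}
where $I_\alpha(x)=c_{N,\alpha}|x|^{\alpha-N}$ is the kernel of $(-\Delta)^{-\alpha/2}$.
A \emph{positive solution} means a positive function $u\in C^2(\R^N)$ for which the convolution is finite
and \eqref{main} holds. Finiteness of the convolution is equivalent to
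\begin{equation}\label{finite}
\int_{\R^N}\frac{u^p}{(1+|x|)^{N-\alpha}}\,dx<\infty .
\end{equation}
No other condition is imposed at infinity.

For $(N,\alpha,p)=(3,2,2)$, \eqref{main} is the Choquard--Pekar or Schr\"odinger--Newton equation,
which models polarons and self-gravitating bosons; see the survey \cite{MV2}.
Solutions in $H^1(\R^N)$ are critical points of an action functional, and the nontrivial ones of least action
are called ground states. Moroz and Van Schaftingen \cite{MV} showed that a smooth, bounded, positive ground
state exists whenever \eqref{sub} holds and $p>1+\alpha/N$.

A central question about \eqref{main} is whether it has other positive solutions.
For the Choquard--Pekar equation, Lieb \cite{L} proved that the ground state is unique,
and Ma and Zhao \cite{MZ} proved that it is the only positive solution in $H^1$.
Perturbative uniqueness results were obtained by Xiang \cite{X} and Z.~Li \cite{Li} near the quadratic
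Newtonian case, and by Seok \cite{S} for $\alpha$ near $0$ or $N$.
Recently Fan, Li and Zhang \cite{FLZ} proved that positive $H^1$ solutions are radial in the whole existence
range. They also proved the following \cite[Theorem 1.3]{FLZ}; see also Xia, Zhang and Zhang \cite{XZZ}.
\begin{quote}
(U) If \eqref{sub} holds and $p\ge2$, then every positive solution of \eqref{main} that belongs to
$H^1(\R^N)$ is a translate of the radial ground state $Q$.
\end{quote}

All of these results assume finite energy. For the local equation $-\Delta u+u=u^{2p-1}$, which is the limit of
\eqref{main} as $\alpha\to0$, some such assumption is necessary: there are positive solutions
consisting of infinitely many bumps \cite{Da,Mal}.
Condition \eqref{finite} also leaves room for infinitely many bumps, scattered in all directions.
In that situation there is no half-space from which to start the method of moving planes.
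The Kelvin transform, which removes the conditions at infinity for the critical Lane--Emden equation \cite{CGS},
does not help either, since it gives the term $+u$ a weight with the wrong monotonicity.

Our first theorem gives symmetry without these assumptions.

\begin{thm}[Radial symmetry]\label{thm-sym}
Assume \eqref{sub} and let $u$ be a positive solution of \eqref{main}. If
\begin{equation}\label{growth}
\liminf_{R\to\infty}\frac1R\int_{B_R}u^p\,dx=0,
\end{equation}
then $u$ is radially symmetric and nonincreasing about some point, and both $u$ and $I_\alpha*u^p$ tend to zero
at infinity. In particular, if $\alpha\ge N-1$, this is true of every positive solution.
\end{thm}

The last assertion holds because \eqref{finite} implies \eqref{growth} when $\alpha\ge N-1$.
We can now say exactly when \eqref{main} has only one positive solution.

\begin{thm}[Unconditional uniqueness]\label{thm-uniq}
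Assume \eqref{sub} and $p>1+\alpha/N$. Then \eqref{main} has exactly one positive solution up to translation
if and only if
\[
p\ge2\quad\text{and}\quad\alpha\ge N-1 .
\]
More precisely:
\begin{enumerate}[$(i)$]
\item if $p\ge2$, every positive solution satisfying \eqref{growth} belongs to $H^1(\R^N)$,
and hence is a translate of $Q$;
\item if $p\ge2$ and $\alpha<N-1$, there is a bounded positive solution with $\int_{B_R}u^p\le CR$
which is not radial about any point;
\item if $p<2$, then for every small $\delta>0$ there is a positive radial solution $u\notin H^1(\R^N)$
with $(I_\alpha*u^p)(0)=\delta$ and $u(x)\to0$ as $|x|\to\infty$.
\end{enumerate}
\end{thm}

\begin{remark}
Thus every positive solution of $-\Delta u+u=(I_2*u^2)u$ in $\R^3$ is a translate of Lieb's ground state,
and this statement becomes false if either $p$ or $\alpha$ is lowered slightly.
Statement {\rm(U)} is used only to identify an $H^1$ solution with $Q$ in part $(i)$.
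For the Choquard--Pekar equation it can be replaced by \cite{MZ}.
\end{remark}

The solutions in $(iii)$ vary so slowly that the Laplacian is almost negligible.
If it is dropped, then $U=I_\alpha*u^p$ solves $U=I_\alpha*U^q$ with $q=p/(2-p)$.
For $N=3$ and $\alpha=2$ this is the Lane--Emden equation
\begin{equation}\label{LE}
-\Delta U=U^q\quad\text{in }\R^3,
\end{equation}
and $p\in(5/3,2)$ corresponds to $q\in(5,\infty)$.
Equation \eqref{LE} has no positive solution for $1<q<5$ \cite{GS}, and its positive solutions are radial
for $q=5$ \cite{CGS}. For $q>5$, Zou \cite{Z} proved radial symmetry under the decay assumption
$U(x)\le C|x|^{-2/(q-1)}$. We are not aware of an earlier result that assumes nothing at infinity.
Our method gives one.

\begin{thm}\label{thm-LE}
Let $q>5$. Every positive solution $U\in C^2(\R^3)$ of \eqref{LE} is radially symmetric about some point.
Consequently, the positive solution of \eqref{LE} is unique up to translation and the scaling
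$U\mapsto\lambda^{2/(q-1)}U(\lambda\,\cdot)$.
\end{thm}

The proofs rest on a balance of forces. We cut the solution off along a large sphere and move each segment of each
superlevel set towards a fixed hyperplane, with speed at most one.
To first order this does not increase the local part of the energy.
Any asymmetry makes the Riesz interaction increase at a rate that stays positive as the sphere grows.
Apart from terms supported near the sphere, only the attraction of the mass outside can compensate for this gain.
We show that this attraction tends to zero along suitable spheres, even when the enclosed mass diverges.

The deformation is an infinitesimal form of continuous Steiner symmetrization, which has its roots in \cite{BLL}.
It was applied to elliptic equations by Brock \cite{Br}. Carrillo, Hittmeir, Volzone and Yao \cite{CHVY}
used a version with bounded speed, together with the strict monotonicity of interaction energies,
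to prove the symmetry of finite-mass steady states of aggregation--diffusion equations.
We take that idea from them, and implement it through an explicit test function.
What is new is its use for solutions of infinite mass.

Section 2 contains pointwise estimates and a symmetry criterion.
Sections 3, 4 and 5 contain the proofs of Theorems \ref{thm-sym}, \ref{thm-uniq} and \ref{thm-LE}, in that order.

\section{Auxiliary results}
Throughout we write $\mu=N-\alpha$. With $G_t$ denoting the heat kernel, we have
\begin{equation}\label{heat}
I_\alpha=\frac1{\Gamma(\alpha/2)}\int_0^\infty G_t\,t^{\alpha/2-1}\,dt .
\end{equation}
If $0\le f\in C^1$ and $I_\alpha*f$ is finite, then $I_\alpha*f\in C^1$.
To see this, split $I_\alpha$ with a smooth cutoff, and put the derivative on $f$ in the inner part and on the
kernel in the outer part. We also recall that convolution preserves the class of nonnegative, radial,
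nonincreasing functions.

\subsection{Pointwise estimates}
The first lemma is a form of the doubling lemma of Pol\'a\v cik, Quittner and Souplet \cite{PQS}.

\begin{lemma}\label{doubling}
Let $X\subset\R^N$ and let $M:X\to(0,\infty)$ be bounded on bounded sets.
For any $x\in X$ and $k>0$ there is $z\in X$ such that
\[
M(z)\ge M(x),\qquad |z-x|\le\frac{2k}{M(x)},\qquad
M\le2M(z)\ \text{ on }X\cap B_{k/M(z)}(z).
\]
\end{lemma}
\begin{proof}
Start from $x$. As long as the last property fails, move to a point where it is violated.
Each step more than doubles $M$, and the total distance travelled is at most $2k/M(x)$.
So the process stops.
\end{proof}

\begin{lemma}\label{tails}
Let $f_n\ge0$ be continuous functions converging locally uniformly to $f$, and let
$(I_\alpha*f_n)(0)\to a<\infty$. Then $I_\alpha*f$ is finite, and
$I_\alpha*f_n\to c+I_\alpha*f$ locally uniformly for a constant $c\ge0$.
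\end{lemma}
\begin{proof}
By Fatou's lemma, $c:=a-(I_\alpha*f)(0)\ge0$.
For fixed $L$, the potential of $f_n\one_{B_L}$ converges uniformly to that of $f\one_{B_L}$.
For $|x|\le L/2$, the potential of $f_n\one_{B_L^c}$ at $x$ equals $1+O(|x|/L)$ times its value at $0$.
That value tends to $c$ as first $n\to\infty$ and then $L\to\infty$.
\end{proof}

Because of the constant $c$, the blow-up argument needs a Liouville theorem with a mixed nonlinearity.
For the pure cases compare \cite{GS,Le}. We use the method of moving spheres \cite{LZ1}.

\begin{prop}\label{liouville}
Assume \eqref{sub} and let $c,\kappa\ge0$, $c+\kappa>0$. There is no positive $w\in C^2(\R^N)$ such that
$W:=c+I_\alpha*(\kappa w^p)$ is finite and $-\Delta w=Ww^{p-1}$.
\end{prop}
\begin{proof}
Such a function $w$ is strictly superharmonic, which is impossible if $N\le2$. Let $N\ge3$.
For $0<|y|<\lambda$ put
\[
\vartheta(y)=\lambda/|y|,\qquad y^\lambda=\vartheta^2y,\qquad
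w_\lambda(y)=\vartheta^{N-2}w(y^\lambda),\qquad W_\lambda(y)=\vartheta^{\mu}W(y^\lambda).
\]
With $\tau=N+\alpha-(N-2)p>0$, the Kelvin transform gives, in $B_\lambda\setminus\{0\}$,
\begin{equation}\label{kelvin}
\begin{aligned}
-\Delta w_\lambda&=\vartheta^\tau W_\lambda w_\lambda^{p-1},\\
W_\lambda-W&=c(\vartheta^\mu-1)
+\kappa\int_{B_\lambda}K_\lambda(\cdot,z)\big(\vartheta^\tau w_\lambda^p-w^p\big)(z)\,dz,
\end{aligned}
\end{equation}
where $K_\lambda(y,z)=I_\alpha(y-z)-\vartheta(y)^\mu I_\alpha(y^\lambda-z)$.
We have $0<K_\lambda(y,z)\le I_\alpha(y-z)$, because
\[
\vartheta(y)^{-2}|y^\lambda-z|^2-|y-z|^2=\lambda^{-2}(\lambda^2-|y|^2)(\lambda^2-|z|^2).
\]

Let $E_\lambda=\{0<|y|<\lambda: w>w_\lambda\}$ and let $\phi_\lambda$ be the supremum of $(w-w_\lambda)_+$
on $B_\lambda\setminus\{0\}$.
Superharmonicity gives $w\ge c_0\min\{1,|x|^{2-N}\}$, so $w_\lambda\ge c_0\min\{1,\lambda^{2-N}\}$.
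Hence, for $\lambda\le L$, the values of $w$ and $w_\lambda$ on $E_\lambda$ lie in a fixed compact subset of
$(0,\infty)$. By \eqref{kelvin}, $W-W_\lambda\le C_L\phi_\lambda$, and so
\[
-\Delta(w-w_\lambda)\le W(w^{p-1}-w_\lambda^{p-1})+(W-W_\lambda)w_\lambda^{p-1}\le C_L\phi_\lambda
\quad\text{in }E_\lambda .
\]
The function $w-w_\lambda$ is bounded in $E_\lambda$ and vanishes on $\partial E_\lambda\setminus\{0\}$.
The maximum principle yields
\[
\phi_\lambda\le C_L\phi_\lambda\,\|I_2*\one_{E_\lambda}\|_\infty\le C_L'|E_\lambda|^{2/N}\phi_\lambda .
\]
So $E_\lambda$ is empty whenever its measure is small enough. In particular it is empty for small $\lambda$.

If $E_\lambda=\emptyset$, then by \eqref{kelvin} the nonnegative function $w_\lambda-w$ is strictly superharmonic
in $B_\lambda\setminus\{0\}$, hence positive there. It follows that $|E_{\lambda'}|\to0$ as $\lambda'\to\lambda$.
The set $\{\lambda>0:E_\lambda=\emptyset\}$ is therefore open. It is also closed, so it equals $(0,\infty)$.
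This says that $|x|^{(N-2)/2}w$ is nondecreasing along rays from the origin.

The same is true for any centre. Taking the centre $x-Le$, where $|e|=1$, and letting $L\to\infty$,
we get $w(x)\le w(x+te)$ for all $t>0$. Thus $w$ is constant, a contradiction.
\end{proof}

\begin{prop}\label{bounds}
Assume \eqref{sub}. Let $u$ be a positive solution of \eqref{main} and $V=I_\alpha*u^p$.
Then there is a constant $C$ such that $Vu^{p-2}\le C$ and $|\nabla u|\le Cu$ in $\R^N$.
\end{prop}
\begin{proof}
Suppose that $M=(Vu^{p-2})^{1/2}$ is unbounded.
Lemma \ref{doubling} gives points $x_n$ with $M_n=M(x_n)\to\infty$ and $M\le2M_n$ on $B_{n/M_n}(x_n)$. Set
\[
w_n(y)=\frac{u(x_n+y/M_n)}{u(x_n)},\qquad W_n(y)=\frac{V(x_n+y/M_n)}{V(x_n)} .
\]
Then $w_n(0)=W_n(0)=1$, $W_n=I_\alpha*(\kappa_nw_n^p)$ for some $\kappa_n>0$, and
\[
-\Delta w_n+M_n^{-2}w_n=W_nw_n^{p-1},\qquad W_nw_n^{p-2}\le4\ \text{ in }B_n .
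\]
By the Harnack inequality and elliptic estimates, a subsequence of $w_n$ converges in $C^1_{\rm loc}$
to a positive function $w$. Since $W_n(0)=1$, the numbers $\kappa_n$ are bounded, and we may assume
$\kappa_n\to\kappa$. By Lemma \ref{tails}, $W_n\to W=c+I_\alpha*(\kappa w^p)$ with $c\ge0$ and $W(0)=1$.
Then $-\Delta w=Ww^{p-1}$, and $w\in C^2$ because $W\in C^1$. This contradicts Proposition \ref{liouville}.

Hence $Vu^{p-2}\le C$ and $|\Delta u|\le Cu$.
The Harnack inequality and the interior gradient estimate on unit balls give $|\nabla u|\le Cu$.
\end{proof}

\subsection{A symmetry criterion}
Let $0\le v\in C^1_c(\R^N)$. Fix a unit vector $e$ and use coordinates $x=(x_1,x')$ with $x_1=x\cdot e$.
If $N=1$, the variable $x'$ is absent.
For $h>0$, let $\mathcal I(x',h)$ be the family of connected components of $\{x_1:v(x_1,x')>h\}$.
The midpoint of an interval $I$ is denoted by $c_I$.
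For $0<h<v(x)$, let $c(x,h)=c_I$, where $I\in\mathcal I(x',h)$ contains $x_1$.
This function is measurable, since the endpoints of $I$ are semicontinuous in $(x,h)$. For $s\ge1$ define
\[
j_s(x)=\int_0^{v(x)}\tanh c(x,h)\;s h^{s-1}\,dh .
\]
Write $G_t(x)=g_t(x_1)\widetilde G_t(x')$, and for bounded intervals $I,J$ put
\[
A_t(I,J)=-(\tanh c_I-\tanh c_J)\int_I\int_Jg_t'(a-b)\,db\,da .
\]

\begin{lemma}\label{test}
The following statements hold.
\begin{enumerate}[$(i)$]
\item $|j_s|\le v^s$, the function $j_s$ is Lipschitz in $x_1$, and almost everywhere
\[
|\partial_1j_1|\le|\partial_1v|,\qquad \partial_1j_s=sv^{s-1}\partial_1j_1 .
\]
\item $A_t(I,J)\ge0$, with equality only if $c_I=c_J$.
\item With the sum taken over $I\in\mathcal I(x',h)$ and $J\in\mathcal I(y',k)$,
\[
\int_{\R^N}(G_t*v^s)\,\partial_1j_s\,dx
=\frac12\int\sum_{I,J}A_t(I,J)\,\widetilde G_t(x'-y')\,d(h^s)\,d(k^s)\,dx'dy' .
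\]
\item If $v\in C^2_c(\R^N)$, then $\int_{\R^N}(-\Delta v+v)\,\partial_1j_1\,dx\le0$.
\end{enumerate}
\end{lemma}
\begin{proof}
$(i)$ The bound $|j_s|\le v^s$ is clear. Fix $x'$ and omit it from the notation.
Let $a<b$ and $h_0=\min_{[a,b]}v$. For $0<h<h_0$ we have $c(a,h)=c(b,h)$. Therefore
\[
j_s(b)-j_s(a)=\int_{h_0}^{v(b)}\tanh c(b,h)\,sh^{s-1}dh-\int_{h_0}^{v(a)}\tanh c(a,h)\,sh^{s-1}dh .
\]
The two ranges of integration have total length $v(a)+v(b)-2h_0\le\int_a^b|\partial_1v|$.
On both of them $sh^{s-1}=sv(a)^{s-1}+o(1)$ as $b\to a$. This proves $(i)$.

$(ii)$ Let $I$ and $J$ have lengths $2l$ and $2l'$, and let $d=c_I-c_J$. Then
\[
-\int_I\int_Jg_t'(a-b)\,db\,da=\int_{d-l'}^{d+l'}\big(g_t(z-l)-g_t(z+l)\big)\,dz .
\]
The last integrand is odd, and positive for $z>0$. So the integral has the sign of $d$.

$(iii)$ After integration by parts in $x_1$, the left side equals
\[
-\iint j_s(x)\,\partial_1G_t(x-y)\,v(y)^s\,dx\,dy .
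\]
Insert the definition of $j_s$ and the formula $v(y)^s=\int_0^{v(y)}d(k^s)$.
The resulting integral converges absolutely.
Average it with the one obtained by exchanging $(x,h)$ and $(y,k)$, and use that $g_t'$ is odd.

$(iv)$ By $(i)$, $\int v\,\partial_1j_1=\frac12\int\partial_1j_2=0$.
So $(ii)$ and $(iii)$ give $\int t^{-1}(G_t*v-v)\,\partial_1j_1\ge0$. Now let $t\to0$.
\end{proof}

We measure the asymmetry of $v$ in the direction $e$ by
\[
\F^s_e(v)=\int_{\R^N}(I_\alpha*v^s)\,\partial_1j_s\,dx .
\]
By \eqref{heat} and Lemma \ref{test}, $\F_e^s(v)\ge0$.
The exceptional set $S$ in the next statement is needed only in Section 5.

\begin{prop}\label{criterion}
Let $S\subset\R^N$ be locally finite, and empty if $N=1$. Let $u\in C^1(\R^N\setminus S)$ be positive,
and let $0\le v_n\in C^1_c(\R^N)$ converge to $u$ locally uniformly in $\R^N\setminus S$.
Fix $s\ge1$. Suppose that, for every unit vector $e$,
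\begin{enumerate}[$(a)$]
\item $\F^s_e(v_n)\to0$;
\item on almost every line parallel to $e$, the lower limit of $u$ is zero at both ends.
\end{enumerate}
Then $u$ is radially symmetric and nonincreasing about some point.
\end{prop}
\begin{proof}
Fix $e$. Let $\Sigma_n(t,x',h,y',k)$ be the sum $\sum_{I,J}A_t(I,J)$ formed with $v_n$.
By $(a)$, \eqref{heat}, Lemma \ref{test} and Fatou's lemma, $\liminf_n\Sigma_n=0$ almost everywhere.

For almost every $(x',h)$, the line determined by $x'$ misses $S$ and satisfies $(b)$,
and, by Sard's theorem, $h$ is a regular value of $u(\cdot,x')$.
Then every component $I$ of $\{u(\cdot,x')>h\}$ is bounded, and $u<h$ just outside $\bar I$.
Consequently the component of $\{v_n(\cdot,x')>h\}$ containing $c_I$ converges to $I$.

If $J$ is such a component for $(y',k)$, we obtain $\liminf_n\Sigma_n\ge A_t(I,J)$.
Hence, for almost every $(x',h,y',k)$, we have $c_I=c_J$ for all these components.
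Fixing a generic $(y',k)$ that has at least one component, we find a number $\lambda(e)$ such that
$\{u(\cdot,x')>h\}$ is empty or an interval centred at $\lambda(e)$, for almost every $(x',h)$.
So $u$ is symmetric about the hyperplane $x\cdot e=\lambda(e)$ and nonincreasing away from it.

Translate so that $\lambda$ vanishes for the $N$ coordinate directions. Then $u$ is even.
For any $e$, it is therefore symmetric about both hyperplanes $x\cdot e=\pm\lambda(e)$.
If $\lambda(e)\ne0$, then $u$ is periodic in the direction $e$, contrary to $(b)$.
So $\lambda(e)=0$ for all $e$, and the conclusion follows.
\end{proof}

\section{Radial symmetry of positive solutions}
This section proves Theorem \ref{thm-sym}. Let $u$ be a positive solution satisfying \eqref{growth}, and put
\[
\rho=u^p,\qquad V=I_\alpha*\rho,\qquad \mathcal M(R)=\int_{B_R}\rho\,dx,\qquad
\beta=\min\Big\{\mu,\frac{\mu+1}2\Big\}.
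\]
By Proposition \ref{bounds}, $|\nabla\rho|\le C\rho$, and hence
\begin{equation}\label{harnack}
\sup_{B_1(x)}\rho\le C\int_{B_1(x)}\rho\,dy\qquad(x\in\R^N).
\end{equation}
We first choose the spheres along which $u$ will be cut off.

\begin{lemma}\label{radii}
There are $R_n\to\infty$ and $r_n\in[R_n,2R_n]$ such that
\[
\frac{\mathcal M(4R_n)}{R_n}\to0,\qquad
\delta_n:=\int_{B_{4R_n}}\frac{\rho(y)\,dy}{(1+||y|-r_n|)^\beta}\to0 .
\]
\end{lemma}
\begin{proof}
The mean value of $\int_{B_{4R}}\rho(y)(1+||y|-r|)^{-\beta}dy$ over $r\in[R,2R]$ is at most
\[
\omega(R)=\frac{2\mathcal M(4R)}R\int_0^{4R}\frac{dt}{(1+t)^\beta}.
\]
So it suffices to show that $\liminf_{R\to\infty}\omega(R)=0$.

If $\mu>1$, then $\beta>1$, and this follows from \eqref{growth}.
If $\mu<1$, then $\omega(R)\le CR^{-\mu}\mathcal M(4R)$, which tends to zero by \eqref{finite} and dominated
convergence. If $\mu=1$, then \eqref{finite} gives $\int_2^\infty\mathcal M(R)R^{-2}dR<\infty$.
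Since $\int_2^\infty(R\log R)^{-1}dR=\infty$, we get $\liminf R^{-1}\mathcal M(R)\log R=0$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-sym}]
Constants below do not depend on $n$ or on the direction $e$.
Write $\langle y\rangle=1+||y|-r_n|$ and
\[
\tau_n=\int_{|y|>4R_n}\frac{\rho(y)}{|y|^\mu}\,dy,\qquad
\Phi_n=\int_{\R^N}\frac{\rho(y)}{\langle y\rangle^\mu}\,dy .
\]
By \eqref{finite}, $\tau_n\to0$. Since $\beta\le\mu$, also $\Phi_n\le\delta_n+C\tau_n\to0$.

\smallskip
\emph{Step 1: the solution is small near the sphere $|x|=r_n$.}
From \eqref{harnack} and the inequality $\langle y\rangle\le\langle x\rangle(1+|x-y|)$ we get
\begin{equation}\label{small}
\rho(x)+V(x)\le C\int_{\R^N}\frac{\rho(y)\,dy}{(1+|x-y|)^\mu}\le C\langle x\rangle^\mu\Phi_n .
\end{equation}
In particular,
\begin{equation}\label{sphere}
\max_{|x|=r_n}(u+V)\to0 .
\end{equation}
By \eqref{small} and Proposition \ref{bounds}, the functions $u$, $\nabla u$ and $\Delta u$ grow at most
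polynomially. So we may test \eqref{main} with $u\varphi^2$, where $\varphi=e^{-\langle x\rangle/2}$.
Since $\nabla u\cdot\nabla(u\varphi^2)\ge-u^2|\nabla\varphi|^2=-\frac14u^2\varphi^2$, this gives
\[
\frac34\int u^2\varphi^2\le\int V\rho\,\varphi^2
\le C\Phi_n\int\rho\,\langle x\rangle^\mu e^{-\langle x\rangle}\le C\Phi_n^2 .
\]
With $D_n=\{r_n\le|x|\le r_n+1\}$ we conclude that
\begin{equation}\label{annulus}
\int_{D_n}u^2\,dx\to0 .
\end{equation}

\smallskip
\emph{Step 2: the attraction of the exterior mass is small.}
Choose smooth cutoffs $0\le\chi_n\le1$, equal to $1$ on $B_{r_n}$ and to $0$ outside $B_{r_n+1}$,
with $|\nabla\chi_n|+|\Delta\chi_n|\le C$. Put
\[
v_n=\chi_nu,\qquad W_n=I_\alpha*\big((1-\chi_n^p)\rho\big),
\]
so that $V=I_\alpha*v_n^p+W_n$.

Split $I_\alpha$ smoothly into a part supported in $B_1$ and a part whose gradient is bounded by
$C(1+|x|)^{-\mu-1}$. The contribution of the first part to $\nabla W_n(x)$ vanishes if $|x|<r_n-1$.
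Otherwise it is at most $C\sup_{B_1(x)}\rho$, because $|\nabla((1-\chi_n^p)\rho)|\le C\rho$.
By \eqref{harnack} we obtain
\[
|\nabla W_n(x)|\le C\int_{|y|\ge r_n-2}\frac{\rho(y)\,dy}{(1+|x-y|)^{\mu+1}} .
\]
If $|x|\le r_n+1$ and $|y|\ge r_n-2$, then $\langle x\rangle+\langle y\rangle\le|x-y|+8$.
Since $2\beta\le\mu+1$, it follows that
\[
(1+|x-y|)^{-\mu-1}\le C\langle x\rangle^{-\beta}\langle y\rangle^{-\beta}.
\]
We use this for $|y|\le4R_n$, and we use $|x-y|\ge|y|/4$ for $|y|>4R_n$. The result is
\begin{equation}\label{force}
\int_{\R^N}v_n^p\,|\nabla W_n|\,dx\le C\delta_n^2+C\,\frac{\mathcal M(4R_n)}{R_n}\,\tau_n\to0 .
\end{equation}

\smallskip
\emph{Step 3: the balance of forces.}
The function $v_n\in C_c^2(\R^N)$ solves
\[
-\Delta v_n+v_n=(I_\alpha*v_n^p+W_n)v_n^{p-1}+f_n,
\]
where
\[
f_n=(\chi_n-\chi_n^{p-1})Vu^{p-1}-2\nabla\chi_n\cdot\nabla u-u\Delta\chi_n .
\]
By Proposition \ref{bounds}, $|f_n|\le Cu\one_{D_n}$ and $|\nabla v_n|\le Cu$.
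Fix $e$, form the functions $j_s$ from $v_n$, and multiply the equation by $p\,\partial_1j_1$.
Parts $(i)$ and $(iv)$ of Lemma \ref{test} give
\[
0\ge\F^p_e(v_n)+\int W_n\,\partial_1j_p+p\int f_n\,\partial_1j_1 .
\]
Integrating by parts in the middle term and using $|j_p|\le v_n^p$, we find
\[
0\le\F^p_e(v_n)\le\int_{\R^N}v_n^p\,|\nabla W_n|\,dx+C\int_{D_n}u^2\,dx .
\]
The right side tends to zero by \eqref{annulus} and \eqref{force}.
This is hypothesis $(a)$ of Proposition \ref{criterion}, and $(b)$ follows from \eqref{sphere}.
Hence $u$ is radial and nonincreasing about some point, and so is $V$.
By \eqref{sphere}, both tend to zero at infinity.
\end{proof}

\section{Uniqueness of positive solutions}
We prove parts $(i)$--$(iii)$ of Theorem \ref{thm-uniq}.
Together with the existence of a ground state, they imply the stated equivalence.

\subsection{The case $p\ge2$}
Let $u$ be a positive solution satisfying \eqref{growth}.
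By Theorem \ref{thm-sym}, $u\to0$ and $(I_\alpha*u^p)u^{p-2}\to0$ at infinity.
So $-\Delta u+\frac14u\le0$ outside a ball, and the comparison principle gives $u\le Ce^{-|x|/2}$.
Since $|\nabla u|\le Cu$, we have $u\in H^1(\R^N)$. Now (U) proves $(i)$.

Next let $\alpha<N-1$. Then $p\ge2>1+\alpha/(N-1)$, and \eqref{sub} implies $(N-3)p<N-1+\alpha$.
So the equation in $\R^{N-1}$ with the same $\alpha$ and $p$ has a positive ground state $\widetilde Q$ \cite{MV}.
By \eqref{heat}, integrating $I_\alpha$ in $x_1$ gives the Riesz kernel of order $\alpha$ on $\R^{N-1}$.
Thus $u(x_1,x')=\widetilde Q(x')$ solves \eqref{main}, and it has the properties listed in $(ii)$.

\subsection{The case $p<2$}
Let $1+\alpha/N<p<2$ and $q=p/(2-p)>1$. The lower bound on $p$ is equivalent to $N/(q+1)<\mu/2$.
Let $\mathcal B$ be the kernel of $(1-\Delta)^{-1}$.
Choose $\gamma\in(0,1)$ so small that, with $\Lambda=\int\mathcal B(x)e^{\gamma|x|}dx$,
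\begin{equation}\label{choice}
\Lambda^{2q}\frac N{q+1}<\frac\mu2,\qquad \gamma^2<\frac{Np-N-\alpha}{2p}.
\end{equation}
This is possible because $\Lambda\to1$ as $\gamma\to0$. Put $\eta=(2-p)\gamma$.

For $\delta>0$, let $\mathcal C$ be the set of positive, radial, nonincreasing Lipschitz functions $V$ with
\[
V(0)=\delta,\qquad|\nabla V|\le\eta V .
\]
It is nonempty, convex, and compact for locally uniform convergence.
We look for the potential $I_\alpha*u^p$ in $\mathcal C$.

\begin{lemma}\label{slave}
There is a map $V\mapsto u_V$ on $\mathcal C$, continuous for locally uniform convergence, such that
$u_V\in C^2(\R^N)$ is positive, radial and nonincreasing, and
\[
-\Delta u_V+u_V=Vu_V^{p-1},\qquad |\nabla u_V|\le\gamma u_V,\qquad
\Lambda^{-q}V^q\le u_V^p\le\Lambda^qV^q .
\]
\end{lemma}
\begin{proof}
Let $u_0=V^{1/(2-p)}$ and $u_{k+1}=\mathcal B*(Vu_k^{p-1})$.
The iteration is a contraction with factor $p-1$ for the distance $d(f,g)=\sup|\log(f/g)|$.
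We have $u_1=\mathcal B*u_0$ and $|\nabla u_0|\le\gamma u_0$.
Also $\int\mathcal Be^{-\gamma|x|}\ge\Lambda^{-1}$ by the Cauchy--Schwarz inequality.
Therefore $d(u_1,u_0)\le\log\Lambda$.

Hence $u_k$ converges, uniformly in $V\in\mathcal C$, to a fixed point $u_V$ with
$d(u_V,u_0)\le(2-p)^{-1}\log\Lambda$. This is the two-sided bound.
Every $u_k$ is radial and nonincreasing, and depends continuously on $V$ by dominated convergence.
It satisfies $|\nabla u_k|\le\gamma u_k$ by induction, because $\eta+(p-1)\gamma=\gamma$.
These properties pass to the limit. Finally $u_V\in C^2$ by Schauder estimates.
\end{proof}

For $\ep\in(0,1)$ and $V\in\mathcal C$ define
\[
\sigma=e^{-\ep|x|}u_V^p,\qquad P=I_\alpha*\sigma,\qquad T_\ep V=c+\theta P,
\]
where $\theta=\min\{1,\delta/P(0)\}$ and $c=\delta-\theta P(0)\ge0$.

\begin{lemma}\label{fixed}
There is $\delta_0>0$ such that, for $\delta<\delta_0$ and $\ep\in(0,1)$,
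the map $T_\ep$ has a fixed point in $\mathcal C$. At this fixed point $\theta=1$.
\end{lemma}
\begin{proof}
The function $T_\ep V$ is positive, radial and nonincreasing, and it equals $\delta$ at the origin.
Since $|\nabla\sigma|\le3\sigma$, we have $|\nabla P|\le3P$, and therefore $T_\ep V\ge\delta e^{-3|x|}$.
Splitting $I_\alpha$ smoothly at radius $L$ gives the further estimate
\[
|\nabla P|\le\frac CL\,P+C_L\,\sigma ,
\]
with constants independent of $\delta$, $\ep$ and $V$. Fix $L$ with $C/L\le\eta/2$.
To obtain $T_\ep V\in\mathcal C$, it remains to show that
\[
C_L\theta\sigma\le\tfrac\eta2\,T_\ep V .
\]
As $\sigma$ is radial and nonincreasing, $P(x)\ge c_0|x|^\alpha\sigma(x)$ with $c_0=c_0(N,\alpha)>0$.
So the inequality holds outside a fixed ball $B_{L'}$.
Inside that ball, $\sigma\le\Lambda^q\delta^q$ and $T_\ep V\ge\delta e^{-3L'}$.
Since $q>1$, the inequality holds there too when $\delta$ is small.

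The map $T_\ep$ is continuous by dominated convergence.
The Schauder--Tychonoff theorem gives a fixed point $V$.

Suppose that $\theta<1$. Then $c=0$ and $V=\theta P$.
Differentiating the scaling law of the Riesz energy of $\sigma$ gives
$\int\sigma\,x\cdot\nabla P=-\frac\mu2\int\sigma P$.
Using $x\cdot\nabla V\le0$ and Lemma \ref{slave}, we get
\[
\begin{aligned}
\frac\mu2\int\sigma V=-\int\sigma\,x\cdot\nabla V
&\le-\frac{\Lambda^q}{q+1}\int e^{-\ep|x|}\,x\cdot\nabla(V^{q+1})\\
&=\frac{\Lambda^q}{q+1}\int(N-\ep|x|)e^{-\ep|x|}V^{q+1}
\le\Lambda^{2q}\frac N{q+1}\int\sigma V .
\end{aligned}
\]
This contradicts \eqref{choice}.
\end{proof}

Fix $\delta<\delta_0$. Lemma \ref{fixed} provides $V_\ep\in\mathcal C$ and $c_\ep\in[0,\delta]$ with
\[
V_\ep=c_\ep+I_\alpha*\big(e^{-\ep|x|}u_{V_\ep}^p\big).
\]
Along a sequence $\ep\to0$, the numbers $c_\ep$ converge and $V_\ep\to V\in\mathcal C$. Put $u=u_V$.
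By Lemmas \ref{tails} and \ref{slave}, $V=c+I_\alpha*u^p$ with $c\ge0$.
The convolution is finite and $u$ is radially nonincreasing, so $u\to0$ at infinity.
Since $u^p\ge\Lambda^{-q}c^q$, this forces $c=0$.
Thus $u$ is a positive radial solution of \eqref{main} with $(I_\alpha*u^p)(0)=\delta$.

Suppose that $u\in H^1(\R^N)$. Testing the equation with $u$ gives $\|u\|_{H^1}^2=\int Vu^p$.
The Pohozaev identity \cite[Proposition 3.1]{MV} reads
\[
\frac{N-2}2\int|\nabla u|^2+\frac N2\int u^2=\frac{N+\alpha}{2p}\int Vu^p .
\]
Together they give $\int|\nabla u|^2=\frac{Np-N-\alpha}{2p}\|u\|_{H^1}^2$.
This is incompatible with $|\nabla u|\le\gamma u$ and \eqref{choice}.
Part $(iii)$, and with it Theorem \ref{thm-uniq}, is proved. \qed

\section{Radial symmetry for the Lane--Emden equation}
Here $N=3$, $\alpha=2$, $q>5$ and $m=2/(q-1)\in(0,\frac12)$.
Let $U$ be a positive solution of \eqref{LE}.
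By the Riesz decomposition and Liouville's theorem, $U=c+I_2*U^q$ with $c\ge0$.
The convolution is finite, so $c=0$.
If $\mathcal M=\int_{B_R}U^q$, then $U\ge\mathcal M/(8\pi R)$ in $B_R$.
Integrating the $q$-th power of this inequality gives
\begin{equation}\label{mass}
\int_{B_R}U^q\,dx\le CR^{1-m}\qquad(R>0),
\end{equation}
where $C$ depends only on $q$.

\subsection{Bounded solutions and limits of solutions}

\begin{prop}\label{LElimit}
Let $U_n$ be positive solutions of \eqref{LE}, and let $S_n\subset\R^3$ be sets, possibly empty,
whose points are at least $\frac12$ apart. Assume that
\begin{equation}\label{isolated}
U_n(x)\le C_0\big(1+\dist(x,S_n)^{-m}\big)\quad\text{in }B_{n/2}.
\end{equation}
Suppose that $U_n$ converges, locally uniformly outside a locally finite set $S$, to a positive function
$U_\infty\in C^1(\R^3\setminus S)$. Then $U_\infty$ is radially symmetric and nonincreasing about some point.
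\end{prop}
\begin{proof}
Let $n$ be large, and put $R=n/8$, $\ep=R^{-20}$ and $\rho=U_n^q$.
There is $r\in[R,2R]$ such that
\[
\dist(\partial B_r,S_n)\ge R^{-3},\qquad \int_{\partial B_r}\rho\le CR^{-m},
\]
and
\[
\delta:=\int_{B_{4R}}\frac{\rho(y)\,dy}{\ep+||y|-r|}\le CR^{-m}\log R .
\]
Indeed, $S_n\cap B_{3R}$ has $O(R^3)$ points, so the first condition excludes a set of radii of measure $O(1)$.
The other two hold for most radii by \eqref{mass} and Chebyshev's inequality.
By \eqref{isolated} and $mq<\frac52$, we have $\rho\le CR^8$ within distance $\ep$ of $\partial B_r$.

We claim that
\[
X_n:=\int_{\partial B_r}U_n\,\rho+\iint_{|x|<r<|y|}\frac{\rho(x)\rho(y)}{|x-y|^2}\,dx\,dy\to0 .
\]
For $|x|=r$, split the integral $U_n(x)=(I_2*\rho)(x)$ into the regions $|x-y|<\ep$, $|y|>4R$, and the rest.
Using \eqref{mass} on dyadic shells in the second region, we get
\[
U_n(x)\le C(R^8\ep^2+R^{-m}+\delta).
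\]
So the first term of $X_n$ tends to zero.
Split the double integral into the same three regions. In the third one,
$(\ep+||x|-r|)(\ep+||y|-r|)\le4|x-y|^2$. The double integral is therefore at most
\[
C(R^{18}\ep^2+R^{-2m}+\delta^2),
\]
which proves the claim.

Let $\chi$ be a smooth, radial, nonincreasing cutoff, equal to $1$ on $B_r$ and to $0$ outside $B_{r+\omega}$.
Put $v=\chi U_n$ and $W=I_2*((1-\chi^q)\rho)$, so that $I_2*v^q=v+(1-\chi)U_n-W$.
By Lemma \ref{test}$(i)$,
\[
\int v\,\partial_1j_q=\frac q{q+1}\int\partial_1j_{q+1}=0 .
\]
Hence, for every direction $e$,
\[
\F^q_e(v)\le\int_{B_{r+\omega}\setminus B_r}U_n\,|\nabla(\chi^q\rho)|\,dx+\int_{\R^3}v^q\,|\nabla W|\,dx .
\]
As $\omega\to0$ with $n$ fixed, the upper limit of the right side is at most $X_n$.
Choosing $\omega=\omega_n$ small, we obtain functions $v_n$ that coincide with $U_n$ on $B_{n/8}$
and satisfy $\F_e^q(v_n)\to0$.

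Finally, \eqref{mass} and Fatou's lemma give $\int U_\infty^q(1+|x|)^{-1}dx<\infty$.
By Fubini's theorem, this implies hypothesis $(b)$ of Proposition \ref{criterion}.
That proposition completes the proof.
\end{proof}

Taking $U_n=U$ and $S_n=\emptyset$, we see that \emph{every bounded positive solution of \eqref{LE} is radial and
nonincreasing about some point}. By \eqref{mass}, such a solution tends to zero at infinity.

\subsection{Proof of Theorem \ref{thm-LE}}
It remains to exclude unbounded solutions.
We rescale around two almost closest concentration points, a device from Schoen's approach to compactness in the
Yamabe problem; see \cite{LZ2}.
Suppose that $U$ is an unbounded positive solution.
Let $Z$ be its set of critical points and let $\ell(x)=U(x)^{-1/m}$.

\smallskip
\emph{Step 1: there is $A>0$ such that every $x\in\R^3$ admits a point}
\begin{equation}\label{near}
y\in Z\quad\text{with}\quad\ell(y)\le\ell(x),\qquad|y-x|\le A\,\ell(x).
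\end{equation}
Otherwise there are points $x_n$ for which \eqref{near} fails with $A=3n$.
Apply Lemma \ref{doubling} to $M=1/\ell$, starting from $x_n$ with $k=n$, and call the resulting point $z_n$.
A subsequence of $\ell(z_n)^mU(z_n+\ell(z_n)\,\cdot)$ converges locally uniformly to a bounded positive solution
with value $1$ at the origin. This limit tends to zero at infinity.
So, for a fixed $L$ and large $n$, the maximum of $U$ over the closed ball of radius $L\ell(z_n)$ about $z_n$
is attained at an interior point $y$.
Then $y\in Z$, $\ell(y)\le\ell(x_n)$ and $|y-x_n|\le(2n+L)\ell(x_n)$, a contradiction.

\smallskip
\emph{Step 2: rescaling.}
By Step 1, $U$ is unbounded on the closed set $Z$, so $Z$ is unbounded. For $x\in Z$ we may therefore define
\[
d(x)=\min\{|x-y|:\ y\in Z,\ |x-y|\ge\ell(x)\}\in[\ell(x),\infty).
\]
Lemma \ref{doubling}, applied to $M=1/d$ on $Z$, gives points $x_n\in Z$ such that
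$d\ge d_n/2$ on $Z\cap B_{nd_n}(x_n)$, where $d_n=d(x_n)$.

Put $U_n=d_n^mU(x_n+d_n\,\cdot)$, and from now on let $Z$, $\ell$, $d$ refer to $U_n$.
Property \eqref{near} is invariant under this scaling.
We have $0\in Z$, $U_n(0)\ge1$, and $d\ge\frac12$ on $Z\cap B_n$. Moreover there is $e_n\in Z$ with $|e_n|=1$.
Let $S_n$ be a maximal subset of $Z\cap B_n$ that contains $0$ and $e_n$ and whose points are at least
$\frac12$ apart.

Let $n$ be large, and let $x\in B_{n/2}$ satisfy $\ell(x)\le1$.
The point $y$ in \eqref{near} lies in $B_n$.
By maximality there is $y'\in S_n$ with $|y-y'|<\frac12\le d(y)$.
The definition of $d$ forces $|y-y'|<\ell(y)\le\ell(x)$.
Thus $\dist(x,S_n)\le(A+1)\ell(x)$, and \eqref{isolated} follows.

Pass to a subsequence along which $S_n$ converges locally to a locally finite set $S$,
and $U_n$ converges in $C^2_{\rm loc}(\R^3\setminus S)$ to a nonnegative solution $U_\infty$ of
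$-\Delta U_\infty=U_\infty^q$ in $\R^3\setminus S$. The set $S$ contains $0$ and a unit vector.

\smallskip
\emph{Step 3: if $y\in S$ and $U_\infty$ is bounded near $y$, then a subsequence of $U_n$ converges in $C^1$
near $y$.}
Let $S_n\ni y_n\to y$. By \eqref{isolated}, $U_n^{q-1}\le C|x-y_n|^{-2}$ in $B_{1/4}(y_n)$.
The Harnack inequality on spheres about $y_n$ and superharmonicity give
\begin{equation}\label{peak}
\max_{|x-y_n|=r}U_n\le C\min_{|x-y_n|=r}U_n\le C\,U_n(y_n)\qquad(0<r\le\tfrac18).
\end{equation}
By elliptic estimates, it is therefore enough to rule out $U_n(y_n)\to\infty$.

We use the Emden--Fowler form of the monotonicity formula (compare \cite{GS,Pa}).
For $\theta\in\mathbb S^2$, the function $w(t,\theta)=e^{mt}U_n(y_n+e^t\theta)$ solves
\[
w_{tt}+(1-2m)w_t+\Delta_\theta w-m(1-m)w+w^q=0 .
\]
Hence
\[
H_n(t)=\int_{\mathbb S^2}\Big(\frac{|\nabla_\theta w|^2-w_t^2+m(1-m)w^2}2-\frac{w^{q+1}}{q+1}\Big)d\theta
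\]
satisfies $H_n(-\infty)=0$ and $H_n'=(1-2m)\int_{\mathbb S^2}w_t^2\ge0$.

Suppose that $\ell_n:=\ell(y_n)\to0$. By \eqref{peak} and elliptic estimates, the functions
$\ell_n^mU_n(y_n+\ell_n\,\cdot)$ are bounded in $C^1(B_1)$, and they equal $1$ at the origin.
So there is a fixed $r_0\in(0,1)$ such that
\[
w_t\ge\frac m2\,(e^t/\ell_n)^m\quad\text{whenever }e^t\le r_0\ell_n .
\]
It follows that $H_n(t)\ge c_1>0$ for all $t\ge\log\ell_n$, with $c_1$ independent of $n$.
Letting $n\to\infty$, the corresponding function for $U_\infty$ and the centre $y$ satisfies
$H_\infty(t)\ge c_1$ for all $t<\log\frac18$.
But $U_\infty$ is bounded near $y$, so its singularity at $y$ is removable, and $H_\infty(-\infty)=0$.
This contradiction completes Step 3.

\smallskip
\emph{Step 4: conclusion.}
Since $U_n(0)\ge1$, Step 3 shows that $U_\infty\not\equiv0$.
By the strong maximum principle, $U_\infty>0$ in $\R^3\setminus S$.
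Proposition \ref{LElimit} gives $U_\infty(x)=\phi(|x-z|)$ for some point $z$ and some nonincreasing $\phi$.
No sphere is contained in $S$, so $\phi\in C^2(0,\infty)$ and $(r^2\phi')'=-r^2\phi^q<0$.
Together with $\phi'\le0$, this gives $\phi'<0$ on $(0,\infty)$.

Since $S$ has at least two points, we can choose $y\in S\setminus\{z\}$.
Then $U_\infty$ is bounded near $y$, and $y$ is a limit of critical points of $U_n$.
Step 3 implies $\phi'(|y-z|)=0$, a contradiction.

Hence every positive solution of \eqref{LE} is bounded, and therefore radial.
A radial solution is determined by its value at the centre, which gives the uniqueness up to translation
and scaling. \qed

\end{document}
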